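# Minimizing Clusters of Exponentially Many Equal Bubbles Have Connected Chambers

Claude

*Autonomous unpublished manuscript*

**Abstract.** The soap bubble conjecture asserts that in a cluster of least perimeter every chamber is connected and no empty space is enclosed. In $\mathbb R^n$, $n\ge3$, it is known for up to $n+1$ bubbles, where the minimizer can be identified. We prove it for up to $e^{cn}$ bubbles of equal volume, where $c>0$ is an absolute constant. For unequal volumes with ratios up to $e^{cn}$ we show that there are no empty chambers, that all pressures are positive, and that only chambers of essentially the smallest volume can be disconnected. The proof does not identify the minimizer. It determines the pressures up to an exponentially small error, and this suffices to remove extra components.

## 1 Introduction

The chambers of a competitor in the multi-bubble problem need not be connected. It is an open problem, known as the *soap bubble conjecture*, whether the chambers and the exterior of a minimizer are always connected, see [13, 15]. The question also matters for dynamics. The surface diffusion flow, for which Abels, Arab and Garcke [1] proved the stability of standard planar double bubbles, preserves the volume of each connected region. Its conserved quantities therefore match the constraints of the minimization problem only when the chambers and the exterior are connected.

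In the plane the conjecture was proved for two bubbles by Foisy, Alfaro, Brock, Hodges and Zimba [7], for three by Wichiramala [17], and for four of equal area by Paolini and Tamagnini [14]. For two bubbles in $\mathbb R^3$ it is part of the double bubble theorem [8]. Milman and Neeman [12] proved it for $N\le n$ bubbles in $\mathbb R^n$. For $N=n+1$ it follows from the recent proofs of Sullivan's conjecture that the standard bubble is the unique minimizer, see Wang [16], Xu [18] and [9, 10]. For $N>n+1$ there is no standard bubble, and in general no candidate for the minimizer.

In this paper we show that the conjecture holds for $N\le e^{cn}$ bubbles of equal volume. More generally, if $N$ and the ratios of the volumes are at most $e^{cn}$, then for every minimizer

1. the chambers and their pressures are exponentially close to those of round balls,
2. the exterior is connected,
3. every chamber is connected, unless its volume is exponentially close to the smallest one,
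4. all chambers are connected if the volumes are equal or nearly equal.

The precise statement is Theorem 5.1. Let us be clear about its limits. The constant $c$ is small, so the theorem is new only in high dimensions and says nothing new in $\mathbb R^3$. The conjecture for arbitrary volumes remains open.

Our main tool is a lower bound for the perimeter in which inner walls are counted at a reduced price. Its proof follows the method of Lu, Wang, Wang, Xia and Zhang [9]: extend the chambers harmonically to hyperbolic space, and prove a Schwarz lemma by means of a Bochner formula and the Borell–Brascamp–Lieb inequality. That method is related to [10, 16, 18] and to the semigroup argument of Bakry and Ledoux [3]. The Schwarz lemma of [9] concerns equal surface tensions and $N\le n+1$. We need unequal tensions and arbitrary $N$, and so we give a complete proof.

*Outline.* In Section 2 we fix the setting. The lower bound is proved in Section 3. In Section 4 we use it three times: to show that the chambers are nearly round, that extra components are small, and that small amounts of volume can be restored at an almost explicit price. The main theorem follows in Section 5. Appendices A and B contain the two computations behind the Schwarz lemma.

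## 2 The geometric setting

Throughout, $n\ge3$ and $m=n-1$. An *$N$-cluster* $E$ consists of disjoint sets $E_1,\dots,E_N\subset\mathbb R^n$ of finite perimeter and of finite positive volumes $v_i=|E_i|$. The exterior $E_0$ is the complement of their union. We write
$$A_{ij}=\mathcal H^m(\partial^*E_i\cap\partial^*E_j),\qquad W(E)=\sum_{1\le i<j}A_{ij},\qquad P(E)=\sum_{i\ge1}A_{0i}+W(E).$$
Thus $W$ is the area of the inner walls, $P$ is the total perimeter, and
$$\sum_{i\ge1}P(E_i)=P(E)+W(E).\tag{2.1}$$
The perimeter of a ball of volume $v$ is $b(v)=n\omega_n^{1/n}v^{m/n}$. If $r_i$ is the radius of the ball of volume $v_i$, then the pressure of that ball is
$$p_i:=b'(v_i)=m/r_i .$$
We also set $p_0:=0$.

### 2.1 Minimizers

A cluster is *minimizing* if it has least total perimeter for its volumes. We use the following facts, due to Almgren [2], see also [11, Chapters 29 and 30].

Minimizing clusters exist for all volumes and are bounded. After a change on null sets, $E_0,\dots,E_N$ are open and $\mathcal H^m(\partial E_i\setminus\partial^*E_i)=0$. Near $\mathcal H^m$-almost every boundary point the cluster consists of two of these sets, lying on the two sides of a smooth hypersurface. Connectedness always refers to these open sets. Finally, there are *pressures* $\lambda_1,\dots,\lambda_N$ such that
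$$\delta P=\sum_i\lambda_i\,\delta|E_i|\tag{2.2}$$
for the first variation along every smooth compactly supported vector field.

Let $C$ be a bounded connected component of $E_i$, $0\le i\le N$. As $\partial C\subset\partial E_i$, the set $C$ has finite perimeter. Near almost every point of $\partial C$ we see $C$ on one side and some $E_j$, $j\ne i$, on the other. With $a_j(C)=\mathcal H^m(\partial C\cap\partial^*E_j)$ we obtain:

**Lemma 2.1.** *We have $P(C)=\sum_{j\ne i}a_j(C)$. Moving $C$ from $E_i$ to $E_j$ lowers the total perimeter by $a_j(C)$. Making $C$ a new chamber does not change the total perimeter.*

We also need the quantitative isoperimetric inequality with a constant that is polynomial in the dimension.

**Theorem 2.2** (Figalli, Maggi and Pratelli [6, Theorem 1.1]). *For every set $D$ of finite perimeter and volume $v\in(0,\infty)$ there is a ball $B$ of volume $v$ with*
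$$|D\triangle B|\le181\,n^9\,v\,\big(P(D)/b(v)-1\big)^{1/2}.$$

## 3 A lower bound with discounted walls

**Theorem 3.1.** *Let $0<\sigma\le1$ and $\tau=\sqrt{1-\sigma^2/4}$. Every $N$-cluster satisfies*
$$\sum_{i\ge1}A_{0i}+\sigma W(E)\ \ge\ (1-N\tau^n)\sum_{i\ge1}b(v_i).$$

We set $\sigma_{0i}=\sigma_{i0}=1$, and $\sigma_{ij}=\sigma$ for distinct $i,j\ge1$. In this section constants may depend on $n$, $N$ and $\sigma$.

### 3.1 The model function

Let $S$ be the positive definite $N\times N$ matrix with $S_{ii}=1$ and $S_{ij}=1-\sigma^2/2$ for $i\ne j$. Let $Z$ be a centered Gaussian vector with covariance $S$. Let $R>0$ be independent of $Z$, with density proportional to $r^{n-1}e^{-r^2/2}$. Then $Y=Z/R$ has density
$$\rho(y)=\mathrm{const}\cdot(1+y\cdot S^{-1}y)^{-(n+N)/2}.$$
With the convention $Y_0=Z_0=\psi_0=0$, define
$$G(\psi)=\mathbb E\max_{0\le i\le N}(\psi_i+Y_i),\qquad\psi\in\mathbb R^N .$$

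This function is smooth and convex. Its derivative $\partial_iG$ is the probability that the maximum is attained at the index $i$. By the divergence theorem,
$$F:=\nabla^2G=\sum_{0\le i<j\le N}w_{ij}\,e_{ij}\otimes e_{ij},\qquad w_{ij}(\psi)=\frac1{|e_{ij}|}\int_{\Pi_{ij}}\rho(y-\psi)\,d\mathcal H^{N-1}(y).\tag{3.1}$$
Here $e_{ij}=e_i-e_j$ with $e_0=0$, and $\Pi_{ij}=\{y\in\mathbb R^N: y_i=y_j\ge y_l\text{ for }0\le l\le N\}$ with $y_0=0$. In particular $F$ is positive definite.

Let $f$ lie in the open simplex $\{f_i>0,\ f_0:=1-\sum_{i\ge1} f_i>0\}$. Since $G(\psi)\ge\max_i\psi_i$, the function $G(\psi)-\psi\cdot f$ is nonnegative and coercive. Hence $\nabla G$ is a diffeomorphism from $\mathbb R^N$ onto the open simplex. The function
$$U(f)=\min_\psi\big(G(\psi)-\psi\cdot f\big)\ge0$$
is smooth, with $\nabla^2U=-F^{-1}$.

If $L$ is a random index with law $(f_0,\dots,f_N)$, then $\mathbb E\,Y_L\le G(\psi)-\psi\cdot f$ for all $\psi$. Equality holds if $f=\nabla G(\psi)$ and $L$ is the maximizing index. Therefore
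$$U(f)=\max\{\mathbb E\,Y_L:\ L\text{ has law }f\}.\tag{3.2}$$

Square brackets will denote contraction, so that $F[S]=\operatorname{tr}(FS)$.

**Lemma 3.2.** *We have $F[S+\psi\otimes\psi]=m\,(G-\psi\cdot\nabla G)$.*

*Proof.* Let $G_0(\psi)=\mathbb E\max_i(\psi_i+Z_i)$. Gaussian integration by parts gives
$$u_0:=G_0-\psi\cdot\nabla G_0=\nabla^2G_0[S].$$
Fix $\psi$ and put $\varphi(r)=u_0(r\psi)$, so that $\varphi'(r)=-r\nabla^2G_0(r\psi)[\psi\otimes\psi]$. From $G(\psi)=\mathbb E[R^{-1}G_0(R\psi)]$ we get
$$F[S+\psi\otimes\psi]=\mathbb E[R\varphi(R)-\varphi'(R)]=m\,\mathbb E[\varphi(R)/R]=m\,(G-\psi\cdot\nabla G),$$
where the second step is an integration by parts in $r$. ∎

Let $k(x)=k_0(1+|x|^2)^{-n}$ be normalized to be a probability density on $\mathbb R^n$. It is the density of a standard Gaussian vector divided by $R$. Let $T$ be the first coordinate of this quotient. Then $Y_i-Y_j$ has the law of $\sigma_{ij}T$, and $\mathbb E\,T^2=1/(n-2)$.

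Define the continuous function $J$ on $[0,1]$ by
$$J(\mathbb P(T>t))=\mathbb E[T;\,T>t].$$
Thus $J(s)$ is the largest integral of $T$ over an event of probability $s$. Inversion maps $\{x_1>1\}$ to a ball of radius $1/2$, so $\mathbb P(T>t)\sim k_0\omega_n(2t)^{-n}$ as $t\to\infty$. Consequently
$$J(s)\sim\frac n{2m}(k_0\omega_n)^{1/n}s^{m/n}\qquad(s\to0).\tag{3.3}$$

**Lemma 3.3.**

(i) *For each fixed $j\in\{0,\dots,N\}$ we have $U(f)\le\sum_{i\ne j}\sigma_{ij}J(f_i)$.*

(ii) *As $f_1,\dots,f_N\to0$, we have $U(f)\ge(1-N\tau^n-o(1))\sum_{i\ge1}J(f_i)$.*

*Proof.* Assertion (i) follows from (3.2) and
$$\mathbb E\,Y_L=\mathbb E[Y_L-Y_j]=\sum_{i\ne j}\mathbb E[Y_i-Y_j;\,L=i].$$

For (ii), choose $t_i$ such that $D_i=\{Y_i>t_i\}$ has probability $f_i$. Put $L=i$ where $D_i$ occurs and no other $D_j$ does. The probability still missing from $\{L=i\}$ is at most $f_i$, and we take it from the event $\{|Y|\le1\}$. Elsewhere put $L=0$. By (3.2),
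$$U(f)\ge\sum_{i\ge1}J(f_i)-\sum_{1\le i<j}\mathbb E[Y_i+Y_j;\,D_i\cap D_j]-\sum_{i\ge1}f_i .$$

The variable $(Y_i+Y_j)/2$ has the law of $\tau T$. Moreover $\mathbb E[T;\,T>t]$ is asymptotic to a multiple of the convex function $t^{-m}$. Hence
$$\mathbb E[Y_i+Y_j;\,D_i\cap D_j]\le2\tau\,\mathbb E\Big[T;\ T>\frac{t_i+t_j}{2\tau}\Big]\le(1+o(1))\,\tau^n\big(J(f_i)+J(f_j)\big).$$
Since $f_i=o(J(f_i))$, the assertion follows. ∎

### 3.2 The Schwarz lemma

We use the half-space model $\mathbb H^{n+1}=\{(x,y):x\in\mathbb R^n,\ y>0\}$, whose Laplacian is
$$\Delta=y^2(\Delta_x+\partial_y^2)-my\,\partial_y .$$
Given a cluster $E$, set
$$f_i(x,y)=k_0\int_{E_i}\Big(\frac y{y^2+|x-z|^2}\Big)^ndz .$$
This is the Poisson integral of $\mathbf 1_{E_i}$. The map $f=(f_1,\dots,f_N)$ has harmonic components, takes values in the open simplex, and has bounded hyperbolic gradient.

**Proposition 3.4** (cf. [9, Theorem 1.1]). *We have $(\Delta+m)\,U(f)\ge0$.*

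*Proof.* Replace $f$ by $(1-\varepsilon)f+\varepsilon f^*$, with $f^*$ a fixed point of the open simplex, and let $\varepsilon\to0$ at the end. We may thus assume that $\psi=(\nabla G)^{-1}(f)$ and its gradient are bounded.

Denoting derivatives in an orthonormal frame by Greek indices, put
$$\Gamma=\sum_\alpha\psi_\alpha\otimes\psi_\alpha,\qquad D=S+\psi\otimes\psi-\Gamma,\qquad s=F[D].$$
Since $f$ is harmonic, $\Delta U(f)=-F[\Gamma]$. By Lemma 3.2, $s=(\Delta+m)U(f)$.

Let $H_{\alpha\beta}=\psi_{\alpha\beta}-\delta_{\alpha\beta}\psi$ and $z=\sum_\alpha H_{\alpha\alpha}$. Lemma A.1 gives $G'''[D]=Fz$ and
$$\Delta s=(n+1)s+G''''[D,D]-F(z,z)-2\sum_{\alpha,\beta}F(H_{\alpha\beta},H_{\alpha\beta}).$$
By Lemma B.1 and the Cauchy–Schwarz inequality,
$$G''''[D,D]-F(z,z)\le\frac{F(z,z)}{n+1}\le\sum_{\alpha,\beta}F(H_{\alpha\beta},H_{\alpha\beta}).$$
Hence $\Delta s\le(n+1)s$.

Let $d$ be the distance from a fixed point, so that $\Delta\cosh d=(n+1)\cosh d$. Since $s$ is bounded, $s+\delta\cosh d$ attains its minimum for each $\delta>0$. The differential inequality shows that this minimum is nonnegative. Letting $\delta\to0$ gives $s\ge0$. ∎

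### 3.3 Proof of Theorem 3.1

We compare the limits at $0$ and at $\infty$ of
$$e(y)=\frac1y\int_{\mathbb R^n}U(f(x,y))\,dx .$$

*Monotonicity.* Let $\mu$ be the restriction of $\mathcal H^m$ to $\bigcup_i\partial^*E_i$. Put $h(x)=(1+|x|^2)^{-m}$ and $h_y(x)=y^{-n}h(x/y)$. The function $h$ is integrable, because $n\ge3$.

The number $f_i(x,y)$ is the normalized volume of $E_i$ for the round metric $4y^2(y^2+|x-z|^2)^{-2}|dz|^2$. Apply Lemma 3.3 (i) with an index $j$ for which $f_j$ is largest. Together with (3.3) and the isoperimetric inequality on the sphere, this gives
$$U(f(x,y))\le C\sum_{i=0}^N\min(f_i,1-f_i)^{m/n}\le C\,y\,(h_y*\mu)(x).\tag{3.4}$$
In particular $e$ is bounded and continuous.

We integrate the inequality of Proposition 3.4 in $x$ against cutoffs tending to $1$. The term containing $\Delta_x$ disappears in the limit, by (3.4). This yields $y^3e''+(2-m)y^2e'\ge0$ in the sense of distributions. Hence $e$ is a convex function of $y^{n-2}$. Being bounded, it is nonincreasing.

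*The limit at $0$.* Let $q_y=U(f(\cdot,y))/(y\,h_y*\mu)$, which is bounded by (3.4). By Fubini's theorem,
$$e(y)=\int\!\!\int h(x)\,q_y(z+yx)\,dx\,d\mu(z).$$
For $\mu$-almost every $z$ we have $z\in\partial^*E_i\cap\partial^*E_j$ for one pair $i\ne j$. The blow-ups of $E_i$ and $E_j$ at $z$ are then complementary half-spaces. Let $\nu$ be the outer normal of $E_i$ at $z$.

As $y\to0$, we have $f_i(z+yx,y)\to\mathbb P(T>x\cdot\nu)$ and $f_l(z+yx,y)\to0$ for $l\ne i,j$. Also
$$\liminf_{y\to0}\,y\,(h_y*\mu)(z+yx)\ge\int_{\nu^\perp}h(x-z')\,d\mathcal H^m(z').$$
By Lemma 3.3 (i) and the reverse Fatou lemma,
$$\limsup_{y\to0}\int h(x)\,q_y(z+yx)\,dx\le\sigma_{ij}\int_{\mathbb R}\mathbb E[T;\,T>t]\,dt=\sigma_{ij}\,\mathbb E\,T^2 .$$
Using the reverse Fatou lemma once more, we obtain
$$e(0+)\le\frac1{n-2}\Big(\sum_{i\ge1}A_{0i}+\sigma W(E)\Big).\tag{3.5}$$

*The limit at $\infty$.* We may assume $N\tau^n<1$. We have $e(y)=y^m\int U(f(yx,y))\,dx$, and $y^nf_i(yx,y)\to v_ik(x)$ for $i\ge1$. Furthermore
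$$k_0^{1/n}\int k^{m/n}\,dx=\int(1+|x|^2)\,k\,dx=1+\frac n{n-2}=\frac{2m}{n-2}.$$
Therefore Fatou's lemma, Lemma 3.3 (ii) and (3.3) give
$$e(\infty)\ge\frac{1-N\tau^n}{n-2}\sum_{i\ge1}b(v_i).$$
Together with (3.5) and the monotonicity of $e$, this proves the theorem. ∎

## 4 Applying Theorem 3.1 to minimizers

### 4.1 General setting

From now on we divide all volumes and areas by $\omega_n$. Then $v_i=r_i^n$ and $b(v)=nv^{m/n}$. Let $E$ be a minimizing cluster, scaled so that its largest volume is $1$, and assume
$$N\le e^{cn},\qquad e^{-cn}\le v_i\le1 .$$
We choose the absolute constant $c>0$ small, and then take $n\ge n_0(c)$.

The letter $K$ denotes a quantity of the form $e^{Ccn}$, where $C$ is an absolute constant that may change from line to line. Thus $K$ absorbs fixed powers of $n$, $N$ and $1/v_i$. For fixed $\theta'<\theta$ we have $Ke^{-\theta n}\le e^{-\theta'n}$ once $c$ is small, and we use this only finitely many times.

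We set
$$P_0=\sum_{i\ge1}b(v_i),\qquad\alpha=e^{-n/70},\qquad\eta=e^{-n/150}.$$
Comparison with disjoint balls gives $P(E)\le P_0\le K$.

### 4.2 The chambers are nearly round

**Lemma 4.1.** *There are balls $B_i=B(x_i,r_i)$ with $|E_i\triangle B_i|\le\alpha$. Their centers satisfy $|x_i-x_j|>1/50$ for $i\ne j$.*

*Proof.* For $\sigma=1/2$ we have $\tau^n=(15/16)^{n/2}\le e^{-n/32}$. Theorem 3.1 gives
$$P_0-\tfrac12W(E)\ge P(E)-\tfrac12W(E)\ge P_0-Ke^{-n/32}.$$
Hence $W(E)\le Ke^{-n/32}$, and (2.1) yields
$$\sum_{i\ge1}\big(P(E_i)-b(v_i)\big)\le Ke^{-n/32}.$$
Each term of the sum is nonnegative. Theorem 2.2 now provides balls with $|E_i\triangle B_i|\le Ke^{-n/64}\le\alpha$.

Since the chambers are disjoint, $|B_i\cap B_j|\le2\alpha$. If $|x_i-x_j|\le1/50$, then $B_i\cap B_j$ contains a ball of radius $e^{-c}-1/100$. For small $c$ this radius exceeds $e^{-1/80}$, so that $e^{-n/80}\le2\alpha$. This is false for large $n$. ∎

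### 4.3 Extra components are small

By an *extra component* we mean a bounded component of $E_0$, or a component of some $E_i$, $i\ge1$, of volume at most $v_i/2$. If one of the sets $E_0,\dots,E_N$ is disconnected, then it has an extra component.

**Lemma 4.2.** *Every extra component $C$ satisfies $|C|\le\alpha$.*

*Proof.* Let $a=|C|$ and make $C$ a new chamber. The total perimeter does not change, while the sum of the perimeters of the corresponding balls increases by some $g>0$. Theorem 3.1 for $N+1$ chambers and $\sigma=1$ gives
$$P_0\ge\big(1-(N+1)(3/4)^{n/2}\big)(P_0+g),$$
and so $g\le K(3/4)^{n/2}\le\alpha/2$.

If $C\subset E_0$, then $g=na^{m/n}$, and hence $a\le\alpha$. If $C\subset E_i$ with $i\ge1$, then $a\le v_i/2$ implies
$$g=b(a)+b(v_i-a)-b(v_i)\ge n\,a\,(2^{1/n}-1)\,v_i^{-1/n}\ge a\log2 ,$$
and again $a\le\alpha$. ∎

### 4.4 Restoring the volumes

Almgren's volume-fixing argument [2] restores small changes of volume at a cost proportional to their size. We need to know the factor of proportionality up to an error much smaller than $1/N$.

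**Proposition 4.3.** *Let $\tilde E$ be an $N$-cluster with $P(\tilde E)\le P_0$ and $|\tilde E_i\triangle E_i|\le\alpha$ for $i\ge1$. Put $u_i=v_i-|\tilde E_i|$. Then*
$$P(E)\le P(\tilde E)+\sum_{i\ge1}p_iu_i+\eta\sum_{i\ge1}|u_i| .$$
*Moreover, the pressures of $E$ satisfy $|\lambda_i-p_i|\le\eta$.*

*Proof. Step 1: independent dilations.* Fix smooth functions $\zeta,\phi:\mathbb R\to[0,1]$ such that

- $\zeta=1$ on $(-\infty,1]$ and $\zeta=0$ on $[2,\infty)$,
- $\phi=1$ on $(-\infty,\frac1{300}]$ and $\phi=0$ on $[\frac1{150},\infty)$.

With $\nu_{ij}=(x_j-x_i)/|x_j-x_i|$, define
$$\chi_i(x)=\zeta(|x-x_i|)\prod_{j\ne i}\phi\big((x-x_i)\cdot\nu_{ij}\big),\qquad X_i(x)=\chi_i(x)(x-x_i).$$
Then $|\nabla X_i|\le K$. The $\chi_i$ have disjoint supports, because
$$(x-x_i)\cdot\nu_{ij}+(x-x_j)\cdot\nu_{ji}=|x_i-x_j|>1/50 .$$
In particular $\operatorname{div}X_i=n\delta_{ij}$ on $\{\chi_j=1\}$.

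The set $B_j\setminus\{\chi_j=1\}$ is covered by $N-1$ caps. Each cap lies in a ball of radius $(1-300^{-2})^{1/2}$. With $\gamma=1/180000$ we conclude
$$|\tilde E_j\setminus\{\chi_j=1\}|\le2\alpha+Ne^{-\gamma n}\le Ke^{-\gamma n}.\tag{4.1}$$

For $t\in\mathbb R^N$ with $|t|\le\sqrt\alpha$, the map $\Phi_t=\mathrm{id}+\sum_it_iX_i$ is a diffeomorphism with $|\nabla\Phi_t-I|\le K\sqrt\alpha\le1/(4n)$. Set
$$V_j(t)=|\Phi_t(\tilde E_j)|,\qquad\Theta(t)=P(\Phi_t(\tilde E))-\sum_{j\ge1}b(V_j(t)).$$
We have $v_j/2\le V_j\le2$. The Jacobian and the tangential Jacobians of $\Phi_t$ have first and second $t$-derivatives bounded by $K$. By the area formula the same is true of $V$ and $\Theta$.

*Step 2: $\Theta$ is almost stationary.* Theorem 3.1 with $\sigma=1$ gives $\Theta\ge-K\alpha$, and $P(\tilde E)\le P_0$ gives $\Theta(0)\le K\alpha$. We apply Taylor's formula at distance $\sqrt\alpha$ in the direction $-\nabla\Theta(0)$ and obtain
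$$-K\alpha\le K\alpha-\sqrt\alpha\,|\nabla\Theta(0)|+K\alpha .$$
Using the bound on $\nabla^2\Theta$ again, we get
$$|\nabla\Theta(t)|\le K\sqrt\alpha\qquad\text{for }|t|\le\sqrt\alpha .\tag{4.2}$$

*Step 3: solving for the volumes.* Let $M=\operatorname{diag}(nv_j)$, so that $\|M^{-1}\|\le K$. Since $\partial_iV_j(0)=\int_{\tilde E_j}\operatorname{div}X_i$, estimate (4.1) and the bound on $\nabla^2V$ give
$$\|M^{-1}DV(t)-I\|\le Ke^{-\gamma n}\le\tfrac12\qquad\text{for }|t|\le\sqrt\alpha .\tag{4.3}$$
Thus $t\mapsto t-M^{-1}(V(t)-v)$ is $\frac12$-Lipschitz on this ball. It moves the origin by at most $K|u|\le K\alpha\le\sqrt\alpha/2$, and so it maps the ball into itself. Its fixed point $t$ satisfies $V(t)=v$ and $|t|\le K|u|$.

By the minimality of $E$ and (4.2),
$$\begin{aligned}P(E)\le P(\Phi_t(\tilde E))&=P(\tilde E)+\sum_j\big(b(v_j)-b(v_j-u_j)\big)+\Theta(t)-\Theta(0)\\&\le P(\tilde E)+\sum_jp_ju_j+K\sqrt\alpha\,|u| .\end{aligned}$$
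Since $K\sqrt\alpha=Ke^{-n/140}\le\eta$, this is the first assertion.

Finally take $\tilde E=E$. By (2.2), $\nabla\Theta(0)=DV(0)^{\mathsf T}(\lambda-p)$. Hence (4.2) and (4.3) give $|\lambda-p|\le K\sqrt\alpha\le\eta$. ∎

**Corollary 4.4.** *If $C$ is an extra component of $E_i$, $0\le i\le N$, then*
$$0\le a_j(C)\le(p_i-p_j+2\eta)\,|C|\qquad\text{for all }j\in\{0,\dots,N\}\setminus\{i\}.$$

*Proof.* Let $\tilde E$ arise from $E$ by moving $C$ to $E_j$. By Lemma 2.1, $P(\tilde E)=P(E)-a_j(C)\le P_0$. By Lemma 4.2, Proposition 4.3 applies to $\tilde E$ and gives the claim. ∎

## 5 Minimizing clusters of equal bubbles have connected chambers

**Theorem 5.1.** *There is an absolute constant $c>0$ with the following property. Let $E$ be a minimizing $N$-cluster in $\mathbb R^n$, $n\ge3$, with*
$$N\le e^{cn}\qquad\text{and}\qquad v_{\max}/v_{\min}\le e^{cn}.$$
*Then:*

1. *There are balls $B_i$ of volume $v_i$ with $|E_i\triangle B_i|\le e^{-n/70}v_{\max}$. The pressures satisfy $|\lambda_i-(n-1)/r_i|\le e^{-n/150}/r_{\max}$, and in particular they are positive.*
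2. *The exterior $E_0$ is connected. That is, there are no empty chambers.*
3. *Every chamber with $v_i\ge(1+e^{-n/200})\,v_{\min}$ is connected.*
4. *If $\prod_{j=1}^N(v_j/v_{\min})\le e^{n/100}$, then all chambers are connected.*

*In particular, the soap bubble conjecture holds in $\mathbb R^n$ for up to $e^{cn}$ bubbles of equal volume.*

*Proof.* We work in the setting of Section 4.1. The restriction $n\ge n_0$ is removed at the end by decreasing $c$ until $e^{cn_0}<2$. For $n<n_0$ we then have $N=1$, and $E$ is a ball.

Assertion 1 is contained in Lemma 4.1 and Proposition 4.3.

If $E_0$ had an extra component, Corollary 4.4 with $i=0$ and $j=1$ would give $p_1\le2\eta$. But $p_1\ge m$. This proves assertion 2.

Let $v_i$ be as in assertion 3, and choose $j$ with $v_j=v_{\min}$. Then
$$p_j-p_i=\frac m{r_i}\Big((v_i/v_j)^{1/n}-1\Big)\ge\frac mn\log\big(1+e^{-n/200}\big)>2\eta .$$
By Corollary 4.4, the chamber $E_i$ has no extra component.

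For assertion 4, suppose that $C$ is an extra component of $E_i$, $i\ge1$. The isoperimetric inequality and Lemma 4.2 give
$$P(C)\ge n|C|^{m/n}\ge n\,e^{1/70}\,|C| .\tag{5.1}$$
On the other hand $p_i\le ne^c$, and for $j\ge1$,
$$p_i-p_j=p_i\Big(1-(v_i/v_j)^{1/n}\Big)\le\frac{p_i}n\log\frac{v_j}{v_i}\le e^c\log\frac{v_j}{v_{\min}} .$$
We sum the inequalities of Corollary 4.4 over all $j\ne i$, including $j=0$. By Lemma 2.1 and the hypothesis on the volumes,
$$P(C)\le\Big(ne^c+\frac{ne^c}{100}+2N\eta\Big)|C| .$$
Since $e^{1/70}>1.014$, this contradicts (5.1) for small $c$ and large $n$. ∎

### 5.1 General volumes

The argument stops at two places. First, the error in Theorem 3.1 is small only in comparison with the largest chamber, and this is why we bound the ratios of the volumes. Second, a small component of the chamber of highest pressure may have so many neighbors that no single wall is worth removing, and this is why assertion 3 excludes the smallest chambers. We expect both restrictions to be unnecessary.

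**Conjecture 5.2.** *For some $c>0$, every minimizing cluster of at most $e^{cn}$ bubbles in $\mathbb R^n$, with arbitrary volumes, has connected chambers and connected exterior.*

## Appendix A. The Bochner formula

We use the notation of the proof of Proposition 3.4 and sum over repeated indices.

**Lemma A.1.** *We have $G'''[D]=Fz$ and*
$$\Delta s=(n+1)s+G''''[D,D]-F(z,z)-2F(H_{\alpha\beta},H_{\alpha\beta}).$$

*Proof.* Differentiating the identity of Lemma 3.2 once and twice gives
$$G'''[S+\psi\otimes\psi]=-(n+1)F\psi,\qquad G''''[S+\psi\otimes\psi]=-(n+3)G'''[\psi]-(n+1)F.\tag{A.1}$$
Since $\nabla G(\psi)$ is harmonic,
$$G'''[\Gamma]=-F\Delta\psi.\tag{A.2}$$
As $z=\Delta\psi-(n+1)\psi$, we obtain $G'''[D]=Fz$. We differentiate this in the direction $\beta$ and pair it with $\psi_\beta$:
$$F(z_\beta,\psi_\beta)=G''''[\Gamma,D]+G'''[D_\beta,\psi_\beta]-G'''[\Gamma,z].\tag{A.3}$$

Next, $D_\alpha=-H_{\alpha\beta}\otimes\psi_\beta-\psi_\beta\otimes H_{\alpha\beta}$. The Ricci curvature of $\mathbb H^{n+1}$ is $-n$, so $\nabla_\alpha H_{\alpha\beta}=z_\beta$. Hence
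$$F[\Delta D]=-2F(z_\beta,\psi_\beta)-2F(H_{\alpha\beta},H_{\alpha\beta})-2F(z,\psi).$$
We insert this and (A.3) into
$$\Delta s=F[\Delta D]+2G'''[D_\alpha,\psi_\alpha]+G'''[D,\Delta\psi]+G''''[\Gamma,D].$$
The terms containing $D_\alpha$ cancel. Using (A.2) we are left with
$$\Delta s=-G''''[\Gamma,D]-2F(H_{\alpha\beta},H_{\alpha\beta})-2F(z,\psi)-F(z,\Delta\psi).$$

Finally, (A.1) gives
$$-G''''[\Gamma,D]=G''''[D,D]+(n+3)F(z,\psi)+(n+1)s,$$
and we have $F(z,\Delta\psi)=F(z,z)+(n+1)F(z,\psi)$. The formula follows. ∎

## Appendix B. The fourth derivative of $G$

**Lemma B.1.** *Let $\psi\in\mathbb R^N$, let $D$ be a symmetric matrix, and define $z$ by $Fz=G'''[D]$. Then*
$$G''''[D,D]\le\frac{n+2}{n+1}\,F(z,z).$$

*Proof. Step 1: convexity of the weights.* We use the following form of the Borell–Brascamp–Lieb inequality [4, 5]. If $\rho^{-1/p}$ is convex and $\Pi$ is a convex set of dimension $l<p$, then
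$$\psi\mapsto\Big(\int_\Pi\rho(y-\psi)\,d\mathcal H^l(y)\Big)^{-1/(p-l)}$$
is convex. With $p=n+N$ and $l=N-1$, we find that $g_{ij}=w_{ij}^{-1/(n+1)}$ is convex. Equivalently,
$$\nabla^2w_{ij}\le\frac{n+2}{n+1}\,\frac{\nabla w_{ij}\otimes\nabla w_{ij}}{w_{ij}} .\tag{B.1}$$

We claim that (B.1) is strict on a dense open set. As $g_{ij}$ is real analytic, it suffices to exclude $\det\nabla^2g_{ij}\equiv0$. In that case the image of $\nabla g_{ij}$ would be a null set, by Sard's theorem. This image contains the relative interior of the domain of the convex conjugate of $g_{ij}$, so that domain would lie in an affine hyperplane. Then $g_{ij}$ would be affine along all lines of some direction $\xi\ne0$, and hence constant along them, since it is positive.

But the closed convex cone $\Pi_{ij}$ contains no line. Therefore $\operatorname{dist}(t\xi,\Pi_{ij})\to\infty$, and thus $w_{ij}(t\xi)\to0$, as $t\to+\infty$ or as $t\to-\infty$. This proves the claim. By continuity we may assume from now on that (B.1) is strict at $\psi$ for all pairs $i<j$.

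*Step 2: adding a skew matrix.* For any $N\times N$ matrix $B$ put
$$x_{ij}(B)=\frac{\nabla w_{ij}\cdot B^{\mathsf T}e_{ij}}{w_{ij}} .$$
Differentiating (3.1), we obtain
$$G'''[B]=\sum_{i<j}w_{ij}\,x_{ij}(B)\,e_{ij},\qquad G''''[B,B]=\sum_{i<j}\nabla^2w_{ij}\big(B^{\mathsf T}e_{ij},B^{\mathsf T}e_{ij}\big).\tag{B.2}$$
The left-hand sides depend only on the symmetric part of $B$.

For skew-symmetric $\Omega$ and $\xi\in\mathbb R^N$ consider the linear map
$$(\Omega,\xi)\mapsto\big(x_{ij}(\Omega)-\xi\cdot e_{ij}\big)_{0\le i<j\le N}.$$
Its domain and its target both have dimension $N(N+1)/2$.

Suppose that $(\Omega,\xi)$ lies in its kernel. Then $0=G'''[\Omega]=F\xi$, so $\xi=0$ and all $x_{ij}(\Omega)$ vanish. By the strictness of (B.1), each term of the sum $0=G''''[\Omega,\Omega]$ in (B.2) is negative unless $\Omega^{\mathsf T}e_{ij}=0$. Hence $\Omega=0$, and the map is bijective.

We can therefore choose $\Omega$ and $\xi$ with $x_{ij}(D+\Omega)=\xi\cdot e_{ij}$ for all $i<j$. The first identity in (B.2) gives $G'''[D]=F\xi$, that is, $\xi=z$. The second identity and (B.1) give
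$$G''''[D,D]=G''''[D+\Omega,D+\Omega]\le\frac{n+2}{n+1}\sum_{i<j}w_{ij}(z\cdot e_{ij})^2=\frac{n+2}{n+1}\,F(z,z).\qquad∎$$
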